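\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}

\title[The large sieve for polynomial and square moduli]{A sharp large sieve for polynomial moduli,\\ and the exponent $3/8$ for square moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Delta_f(Q,N)$ be the best constant in the large sieve inequality for sums of length $N$ and moduli $f(q)$, $q\le Q$, where $f\in\Z[X]$ has degree $k\ge2$. We prove that
\[
\Delta_f(Q,N)\ll_f Q^{k+1}+N+Q^2N^{1-1/k}(\log 2Q)^3 .
\]
For $f=X^k+c$ with $c\neq0$ this is optimal up to the logarithms, for every $k$ and every $N$. It proves a conjecture of Halupczok in a stronger form. For square moduli we prove that
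\[
\Delta_{X^2}(Q,N)\ll_\eps Q^\eps\bigl(Q^3+N+\min\{QN^{4/5},\,Q^{3/2}N^{5/8}\}\bigr).
\]
This improves the known unconditional bounds throughout the range $Q^{5/2}<N<Q^4$ in which Zhao's conjecture is open. At $N=Q^3$ the excess over the conjecture drops from $Q^{2/5}$ to $Q^{3/8}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $f\in\Z[X]$ have degree $k\ge2$ and positive leading coefficient, and write $e(x)=e^{2\pi ix}$. For positive integers $Q,N$ let $\Delta_f(Q,N)$ be the least number such that
\[
\sum_{\substack{1\le q\le Q\\ f(q)\ge1}}\ \sum_{\substack{a=1\\ \gcd(a,f(q))=1}}^{f(q)}
\Bigl|\sum_{M<n\le M+N}z_n\,e\Bigl(\frac{an}{f(q)}\Bigr)\Bigr|^2
\le \Delta_f(Q,N)\sum_{M<n\le M+N}|z_n|^2
\]
for all integers $M$ and all complex $z_n$. The classical large sieve gives
\begin{equation}\label{eq:trivial}
\Delta_f(Q,N)\ll_f\min\{Q^{k+1}+QN,\ Q^{2k}+N\}.
\end{equation}
This is the true order unless $Q^k<N<Q^{2k}$. Zhao \cite{Zhao} conjectured that $\Delta_{X^k}(Q,N)\ll Q^\eps(Q^{k+1}+N)$. The point $N=Q^{k+1}$, where the two terms agree, is called critical.

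\subsection{Polynomial moduli}
Let $Q^k\le N\le Q^{2k}$. Several of the known bounds have the shape
\begin{equation}\label{eq:shape}
\Delta_f(Q,N)\ll NQ^{1+\eps}\,(Q^k/N)^{\sigma},
\end{equation}
where $\sigma=0$ is trivial. Munsch \cite{Mu} obtained $\sigma=1/(k(k+1))$; see also Halupczok and Munsch \cite{HM}. For $f=X^k$, Baier and Lynch \cite{BL} obtained $\sigma=2/(k(k+1))$. Zhao \cite{Zhao} for $X^k$, and Baker, Munsch and Shparlinski \cite{BMS} for general $f$, obtained $\sigma=2^{1-k}$ with an additional term $NQ^{1-\sigma+\eps}$. Halupczok \cite{Ha} conjectured that $\sigma=1/(k(k-1))$ is admissible; see \cite[\S2.2]{HM} and \cite[\S1.3]{BCLZ}.

Baier, Corrigan, Lynch and Zhao \cite{BCLZ}, who give a fuller survey, recently proved the upper bound $Q^\eps(Q^{k+1}+N+Q^kN^{1/2})$ for every $f$. They also proved a lower bound \cite[Theorem~1]{BCLZ}. If $\ell$ is the largest order of vanishing of $f-f(\xi)$ at a point $\xi\in\mathbb C$ with $f(\xi)\ne0$, then for large $Q$ and all $N$,
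\begin{equation}\label{eq:lower}
\Delta_f(Q,N)\gg_f Q^{k+1}+N+Q^{1+k/\ell}N^{1-1/\ell}.
\end{equation}
These bounds settle the case of quadratic polynomials with non-zero discriminant. The order of $\Delta_f$ in degrees $k\ge3$ was left open.

We prove \eqref{eq:shape} with $\sigma=1/k$.

\begin{theorem}\label{thm:poly}
For every $f$ as above and all $Q,N\ge1$,
\[
\Delta_f(Q,N)\ll_f Q^{k+1}+N+Q^2N^{1-1/k}(\log 2Q)^3 .
\]
\end{theorem}

This contains Halupczok's conjecture. For $k\ge3$ it is stronger than that conjecture, and than each upper bound quoted above, throughout $Q^k<N<Q^{2k}$. At the critical point, the exponent saved over the trivial bound grows from order $k^{-2}$ to $1/k$. The polynomial $X^k+c$ with $c\ne0$ has $\ell=k$, so \eqref{eq:lower} shows that no larger $\sigma$ is admissible for all $f$ of degree $k$.

\begin{corollary}
Let $k\ge2$, and let $c$ be a non-zero integer. For large $Q$ and $Q^k\le N\le Q^{2k}$,
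\[
Q^2N^{1-1/k}\ll_{k,c}\Delta_{X^k+c}(Q,N)\ll_{k,c} Q^2N^{1-1/k}(\log Q)^3 .
\]
\end{corollary}

Theorem~\ref{thm:poly} follows from an inverse theorem for small fractional parts, which is uniform in all coefficients. Here $\|x\|$ is the distance from $x$ to the nearest integer.

\begin{theorem}\label{thm:inverse}
Let $k\ge2$, $0<\eta\le1$, $Q\ge2$ and $Q^{-k}\le\delta\le1$. Let $g\in\R[X]$ have degree at most $k$, and let $\beta$ be its coefficient of $X^k$. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] $\#\{1\le q\le Q:\ \|g(q)\|\le\delta\}\ll_{k,\eta}Q\delta^{1/k}(\log Q)^3$.
\item[(b)] There is an integer $r$ with $1\le r\le\eta/\delta$ and $\|r\beta\|\le\eta Q^{-k}$.
\end{enumerate}
\end{theorem}

\subsection{Square moduli}
Baier and Zhao \cite{BZ} proved in 2008 that
\[
\Delta_{X^2}(Q,N)\ll Q^\eps\bigl(Q^3+N+\min\{NQ^{1/2},\,Q^2N^{1/2}\}\bigr).
\]
This gives Zhao's conjecture outside the range $Q^{5/2}<N<Q^4$. At $N=Q^3$ it exceeds the conjecture by $Q^{1/2}$. Baier \cite{B1} lowered the exponent $1/2$ under a hypothesis on additive energies of modular square roots. In \cite{B2} he lowered it to $1/3$ under Hooley's Hypothesis $R^*$. The first unconditional improvement, and the best bound so far, is that of \cite{BCLZ}:
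\[
\Delta_{X^2}(Q,N)\ll Q^\eps\bigl(Q^3+N+Q^{8/5}N^{3/5}\bigr).
\]
Its excess at $N=Q^3$ is $Q^{2/5}$.

\begin{theorem}\label{thm:squares}
For all $Q,N\ge1$ and $\eps>0$,
\[
\Delta_{X^2}(Q,N)\ll_\eps Q^\eps\bigl(Q^3+N+\min\{QN^{4/5},\ Q^{3/2}N^{5/8}\}\bigr).
\]
In particular, $\Delta_{X^2}(Q,Q^3)\ll_\eps Q^{3+3/8+\eps}$.
\end{theorem}

We have $QN^{4/5}<NQ^{1/2}$ for $N>Q^{5/2}$, and $Q^{3/2}N^{5/8}<Q^{8/5}N^{3/5}$ for $N<Q^4$. So there is a power saving over the earlier unconditional bounds at every $N=Q^\theta$ with $5/2<\theta<4$. We do not prove Zhao's conjecture, and we do not reach the conditional exponent $1/3$.

\subsection{Methods and their sources}
Theorem~\ref{thm:inverse} is proved with an interpolation determinant, in the tradition of Bombieri and Pila \cite{BP}. As in Coppersmith's method \cite{Co}, we use high powers of small quantities. The columns are chosen greedily in order of weight, as one chooses standard monomials for a finite set of points. With this choice the lower coefficients of $g$ do not affect the determinant, and we get a bound for the number of points directly, with no auxiliary curve to analyse. A passage to arithmetic progressions supplies the Diophantine condition that is needed on $\beta$.

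For the term $Q^{3/2}N^{5/8}$ we start from an idea of \cite{BCLZ}: for a given pair $(r,b)$, few fractions $a/q^2$ in a short interval make $bq^2-ar$ a square. In \cite{BCLZ} the pairs $(r,b)$ are produced by Weyl sums. Our new ingredient is a covering theorem for primitive lattice points, Proposition~\ref{prop:cover}. Its proof applies Dirichlet's theorem to a modular square root, a device from Zaharescu's work on small values of $\alpha n^2$ \cite{Za}. It also uses a variant of Linnik's argument on the least quadratic non-residue \cite{Li}. The term $QN^{4/5}$ comes from applying Weyl's inequality to many dilates of a cluster of fractions at once.

The proofs of the three theorems use only textbook results. Implied constants may depend on $\eps$, whose value may change from line to line.

\section{Preliminaries}

For $\alpha\in\R$ put
\[
P_f(\alpha)=\#\Bigl\{(q,a)\in\Z^2:\ 1\le q\le Q,\ f(q)\ge1,\ \gcd(a,f(q))=1,\ \Bigl|\frac a{f(q)}-\alpha\Bigr|\le\frac1N\Bigr\}.
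\]
The following reduction is well known.

\begin{lemma}\label{lem:reduce}
We have $\Delta_f(Q,N)\ll N\sup_\alpha P_f(\alpha)$.
\end{lemma}

\begin{proof}
Let $K=\sup_\alpha P_f(\alpha)$. Each fraction $a/f(q)$ is within $1/N$, modulo $1$, of at most $K-1$ others, counted with multiplicity. A greedy colouring splits the fractions into $K$ classes, each $1/N$-spaced modulo $1$. Apply the classical large sieve \cite[Theorem~7.7]{IK} to each class.
\end{proof}

For $v=(n,a)$ and $w=(r,b)$ write $\det(v,w)=nb-ar$.

\begin{lemma}\label{lem:norm}
Let $R,\delta>0$ and $\beta\in\R$, and put $A=R\delta$. Let $\lambda_1\le\lambda_2$ be the successive minima of $\Z^2$ for the norm
\begin{equation}\label{eq:norm}
\nu(n,a)=\max\Bigl\{\frac{|n|}R,\ \frac{|a-\beta n|}\delta\Bigr\}.
\end{equation}
\begin{enumerate}
\item[(i)] $|\det(v,w)|\le2A\,\nu(v)\nu(w)$ for all $v,w\in\R^2$.
\item[(ii)] $1/(2A)\le\lambda_1\lambda_2\le1/A$.
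\item[(iii)] There is a basis $v_1,v_2$ of $\Z^2$ with $\det(v_1,v_2)=1$ and $\nu(v_i)=\lambda_i$. If $v=xv_1+yv_2\in\R^2$, then $|x|\le2\nu(v)/\lambda_1$ and $|y|\le2\nu(v)/\lambda_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from $nb-ar=n(b-\beta r)-r(a-\beta n)$, and it gives the lower bound in (ii). The unit ball has area $4A$, so the upper bound in (ii) is Minkowski's second theorem.

Let $v_1$ be a shortest non-zero vector, and let $v_2$ be shortest among the vectors completing it to a basis. Choose the sign of $v_2$ so that $\det(v_1,v_2)=1$. If $v=xv_1+yv_2\in\Z^2$ has $|y|\ge2$, and $j$ is an integer nearest to $x/y$, then
\[
\nu(v_2)\le\nu(jv_1+v_2)\le\nu(v)/|y|+\nu(v_1)/2\le\nu(v).
\]
Hence $\nu(v_2)=\lambda_2$. Finally, for real $v$ we have $|x|=|\det(v,v_2)|\le2A\lambda_2\nu(v)\le2\nu(v)/\lambda_1$, and similarly for $y$.
\end{proof}

\section{Polynomial moduli}

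\begin{proposition}\label{prop:det}
Let $k\ge2$, $H\ge1$ and $\delta>0$. Let $g\in\R[X]$ have degree at most $k$, and let $\beta$ be its coefficient of $X^k$. Suppose that $\lambda_1\ge4$ for the norm \eqref{eq:norm} with $R=H^k$. Then the set
\[
\mathcal P=\{(h,a)\in\Z^2:\ |h|\le H,\ |a-g(h)|\le\delta\}
\]
has $O_k((\log2H)^2)$ elements.
\end{proposition}

\begin{proof}
Let $n=|\mathcal P|\ge1$. Give the variables $h$ and $a$ the weights $1$ and $k$. The weight of a polynomial is the largest weight of its monomials. With the basis of Lemma~\ref{lem:norm}, define $x,y\in\Z[h,a]$ and $\tilde x,\tilde y\in\R[h,a]$ by
\[
(h^k,a)=xv_1+yv_2,\qquad \bigl(h^k,\ a-g(h)+\beta h^k\bigr)=\tilde xv_1+\tilde yv_2 .
\]
Then $x$ and $y$ are homogeneous of weight $k$. The differences $\tilde x-x$ and $\tilde y-y$ are constant multiples of $g(h)-\beta h^k$, so they have weight less than $k$. At a point of $\mathcal P$ the second vector above has norm at most $1$. Since $\lambda_1\ge4$, Lemma~\ref{lem:norm}(iii) gives
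\begin{equation}\label{eq:small}
|\tilde x|\le\tfrac12,\qquad|\tilde y|\le\tfrac12\qquad\text{on }\mathcal P.
\end{equation}

We have $\R[x,y]=\R[h^k,a]$. Hence the polynomials
\[
h^lx^iy^j\qquad(0\le l<k,\ \ i,j\ge0)
\]
form a basis of $\R[h,a]$. They have integer coefficients and are homogeneous of weight $l+k(i+j)$. List them in order of non-decreasing weight. Go through the list, and keep a polynomial if its restriction to $\mathcal P$ is not in the real span of the restrictions of those kept before. Every function on $\mathcal P$ is the restriction of a polynomial, so exactly $n$ polynomials are kept. Call them $m_s=h^{l_s}x^{i_s}y^{j_s}$ for $1\le s\le n$, in the order of the list. Then
\[
D=\det\bigl(m_s(p)\bigr)_{p\in\mathcal P,\ 1\le s\le n}
\]
is a non-zero integer.

Put $\tilde m_s=h^{l_s}\tilde x^{i_s}\tilde y^{j_s}$. The polynomial $\tilde m_s-m_s$ has smaller weight than $m_s$. It is therefore a real linear combination of polynomials that precede $m_s$ in the list. By the selection rule, its restriction to $\mathcal P$ is a linear combination of the restrictions of $m_1,\dots,m_{s-1}$. So replacing every $m_s$ by $\tilde m_s$ multiplies the matrix by a unipotent triangular matrix, and does not change $D$. Now \eqref{eq:small} gives
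\begin{equation}\label{eq:D}
1\le|D|\le n!\,H^{(k-1)n}\,2^{-\sum_s(i_s+j_s)} .
\end{equation}

Let $J=\lfloor\sqrt{n/(2k)}\rfloor$. The number of basis polynomials with $i+j<J$ is $kJ(J+1)/2\le kJ^2\le n/2$. Hence $\sum_s(i_s+j_s)\ge nJ/2$, and \eqref{eq:D} gives $2^{J/2}\le nH^{k-1}$. Thus $\sqrt n\ll_k\log n+\log2H$, which proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inverse}]
By Chebyshev's estimate there is a constant $c_k$ such that, for every integer $1\le r\le Q^k$, some prime $p\le c_k\log Q$ does not divide $r$. Put
\[
L=(32/\eta)^{1/k}c_k\log Q,\qquad H=\delta^{-1/k}/L .
\]
Then $L^{-k}\le(p/L)^k\le\eta/32$ for each such prime, and $H\le Q$. If $H<1$, then $Q\le QL\delta^{1/k}$ and (a) is trivial. So assume that $H\ge1$. Then $\delta\le L^{-k}\le1/32$.

For an integer $d\ge1$ let
\[
\nu_d(n,a)=\max\bigl\{|n|/H^k,\ |a-\beta d^kn|/\delta\bigr\}.
\]
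This is a norm of the form \eqref{eq:norm} with $A=H^k\delta=L^{-k}$. Call $d$ \emph{good} if $\nu_d(v)\ge4$ for all non-zero $v\in\Z^2$.

Suppose that some $d\le Q/H$ is good. The integers in $[1,Q]$ can be covered by $O(Q/H)$ progressions $\{q_0+dh:\ 0\le h\le H\}$. The coefficient of $h^k$ in $g(q_0+dh)$ is $\beta d^k$, so Proposition~\ref{prop:det} applies to each progression. The total count is $\ll_k(Q/H)(\log Q)^2$, which is (a).

Suppose now that no $d\le Q/H$ is good. In particular $d=1$ is not good, so there is a primitive vector $(r,b)$ with
\[
|r|<4H^k,\qquad\xi:=|b-\beta r|<4\delta .
\]
Since $4\delta<1$, we have $r\ne0$, and we may take $r>0$. Also $r\le4L^{-k}/\delta\le\eta/\delta\le Q^k$. To obtain (b) it remains to show that $\xi\le\eta Q^{-k}$, and we may assume that $\xi>0$.

Choose a prime $p\le c_k\log Q$ with $p\nmid r$. Let $d$ be the least power of $p$ with $d^k\xi\ge4\delta$. Then $d^k\xi<4p^k\delta$. The vector $w=(r,bd^k)$ is primitive and satisfies $4\le\nu_d(w)<4p^k$. So every non-zero integer vector parallel to $w$ has norm at least $4$. For an integer vector $v$ not parallel to $w$, Lemma~\ref{lem:norm}(i) gives
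\[
\nu_d(v)\ge\frac{L^k}{2\nu_d(w)}\ge\frac{L^k}{8p^k}\ge4 .
\]
Thus $d$ is good, and hence $d>Q/H$. It follows that
\[
\xi<4p^k\delta d^{-k}<4p^k\delta H^kQ^{-k}=4(p/L)^kQ^{-k}\le\eta Q^{-k}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Let $c$ be the leading coefficient of $f$, and let $B$ be the sum of the absolute values of its coefficients. By \eqref{eq:trivial} we may assume that $2BQ^k<N\le Q^{2k}$. Put $\delta=BQ^k/N$, so that $Q^{-k}\le\delta<1/2$. Each pair $(q,a)$ counted by $P_f(\alpha)$ satisfies $|a-\alpha f(q)|\le\delta$, and $q$ determines $a$.

Apply Theorem~\ref{thm:inverse} with $g=\alpha f$, $\beta=c\alpha$ and $\eta=1/(3B)$. In case (a),
\[
P_f(\alpha)\ll_f Q^2N^{-1/k}(\log Q)^3 .
\]
In case (b) choose $b\in\Z$ with $|cr\alpha-b|\le\eta Q^{-k}$. Every pair counted then satisfies
\[
|cra-bf(q)|\le cr\,|a-\alpha f(q)|+|cr\alpha-b|\,f(q)\le c\eta+B\eta<1 .
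\]
So $a/f(q)=b/(cr)$. The left side is a reduced fraction, so $f(q)$ is determined, and $P_f(\alpha)\le k$. Lemma~\ref{lem:reduce} completes the proof.
\end{proof}

\section{Square moduli: the first bound}\label{sec:sq}

By \eqref{eq:trivial}, in proving Theorem~\ref{thm:squares} we may assume that $Q$ is large and that $Q^2\le N\le Q^4$. Fix $\alpha\in\R$, and put
\[
\delta=\frac{Q^2}N,\qquad A=Q^2\delta=\frac{Q^4}N,\qquad
\nu(n,a)=\max\Bigl\{\frac{|n|}{Q^2},\ \frac{|a-\alpha n|}\delta\Bigr\}.
\]
Let
\[
S=\bigl\{(q^2,a):\ 1\le q\le Q,\ \gcd(a,q)=1,\ |a/q^2-\alpha|\le1/N\bigr\}.
\]
The elements of $S$ are primitive vectors of norm at most $1$, and $|S|=P_{X^2}(\alpha)\le3Q$. For non-zero $w\in\Z^2$ put
\[
T(w)=\{v\in\Z^2:\ \det(v,w)\text{ is a perfect square}\},
\]
where $0$ counts as a square. Note that $T(n^2w)=T(w)$ for every integer $n\ge1$.

The next lemma is our version of the observation from \cite{BCLZ} mentioned in the introduction.

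\begin{lemma}\label{lem:one}
Let $w=(r,b)\in\Z^2$, where $r\ne0$ and $\gcd(r,b)$ is squarefree. Then
\[
|S\cap T(w)|\ll|r|^\eps\Bigl(1+\sqrt{\delta/\nu(w)}\Bigr).
\]
\end{lemma}

\begin{proof}
Let $(q^2,a)\in S$ satisfy $bq^2-ar=t^2$ with $t\ge0$. Since $r\ne0$, the pair $(q,t)$ determines $a$. Put $m=\gcd(q,t)$. Then $m^2\mid ar$, and so $m^2\mid r$ because $\gcd(a,q)=1$. Write $q=mq'$, $t=mt'$ and $r'=|r|/m^2$. Then $t'^2\equiv bq'^2\pmod{r'}$. A prime dividing $q'$ and $r'$ would divide $t'$, so $\gcd(q',r')=1$. Therefore
\begin{equation}\label{eq:lattice}
t'\equiv\rho q'\pmod{r'}
\end{equation}
for some $\rho$ with $\rho^2\equiv b\pmod{r'}$.

Consider this quadratic congruence modulo a prime power $p^j\,\|\,r'$. If $p\nmid b$, it has at most two solutions, or four when $p=2$. If $p\mid b$ and $j=1$, it has one. If $p\mid b$ and $j\ge2$, it has none, since then $p^2\nmid b$. So there are $O(|r|^\eps)$ choices for $(m,\rho)$. Fix one of them.

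Put $z=b-\alpha r$ and $\gamma=|r|/N$, so that $\max\{|z|,\gamma\}=\delta\nu(w)$. We have
\[
\bigl|(t'/q')^2-z\bigr|=|r|\,\bigl|a/q^2-\alpha\bigr|\le\gamma .
\]
If $z<-2\gamma$ there are no solutions. Otherwise $t'/q'$ lies in a fixed interval $I$. Its length is at most $\sqrt{3\gamma}$ if $|z|\le2\gamma$, and at most $2\gamma/\sqrt z$ if $z>2\gamma$. In both cases $|I|\ll\gamma/\sqrt{\delta\nu(w)}$.

The points $(q',t')$ thus lie in a triangle with a vertex at the origin and area $Q^2|I|/(2m^2)$. They have distinct slopes, and they belong to the lattice \eqref{eq:lattice}, which has determinant $r'$. Order them by slope. Consecutive points span, with the origin, triangles of area at least $r'/2$. These have disjoint interiors and lie in the large triangle. So the number of points is at most
\[
1+\frac{Q^2|I|}{|r|}\ll1+\frac{Q^2}{N\sqrt{\delta\nu(w)}}=1+\sqrt{\delta/\nu(w)}.\qedhere
\]
\end{proof}

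\begin{lemma}\label{lem:lines}
Let $w=(r,b)$ be primitive, with $1\le|r|\le Q^4$. Then
\[
|S|\ll Q^\eps\bigl(1+A\nu(w)+Q\delta\bigr).
\]
\end{lemma}

\begin{proof}
Put $M=2A\nu(w)$. Since $|S|\le3Q$, we may assume that $M\le Q$. At most one $v\in S$ has $\det(v,w)=0$. For every other $v\in S$, Lemma~\ref{lem:norm}(i) shows that $\det(v,w)=ct^2$ with $c$ squarefree and $1\le|c|\le M$. Then $v\in T(cw)$. Lemma~\ref{lem:one} gives
\[
|S|\ll1+Q^\eps\sum_{1\le c\le M}\Bigl(1+\sqrt{\frac\delta{c\,\nu(w)}}\Bigr)\ll Q^\eps\bigl(1+M+\sqrt{A\delta}\bigr),
\]
and $\sqrt{A\delta}=Q\delta$.
\end{proof}

\begin{proposition}\label{prop:dilate}
Let $C\ge1$ be an integer with $C^2\delta\le1/4$. Then
\[
|S|\ll Q^\eps\bigl(1+C^2Q\delta+(Q/C)^{1/2}\bigr).
\]
\end{proposition}

\begin{proof}
Put $Q_1=CQ$ and $\delta_1=C^2\delta$. Consider the pairs
\[
(n,a')=(cq,c^2a)\qquad\text{with }1\le c\le C,\ \ (q^2,a)\in S.
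\]
They are distinct, because $a'/n^2=a/q^2$ determines $a$ and $q$, and then $n$ determines $c$. They satisfy $|a'-\alpha n^2|\le\delta_1\le1/4$, so $n$ determines $a'$. Hence
\[
C|S|\le K:=\#\{1\le n\le Q_1:\ \|\alpha n^2\|\le\delta_1\}.
\]

By Dirichlet's theorem there are coprime integers $r,b$ with
\[
1\le r\le Q_1/\delta_1\le Q^3,\qquad|b-\alpha r|\le\delta_1/Q_1 .
\]
If $r\le Q_1$, then $A\nu(r,b)=\max\{r\delta,\,Q^2|b-\alpha r|\}\le CQ\delta$, and Lemma~\ref{lem:lines} gives the result.

Suppose that $r>Q_1$. Put $H=\lfloor1/(2\delta_1)\rfloor$, so that $Q_1<r\le4HQ_1$. Majorising by the Fej\'er kernel gives
\[
K\ll\frac{Q_1}H+\frac1H\sum_{1\le h\le H}|W_h|,\qquad W_h=\sum_{1\le n\le Q_1}e(h\alpha n^2).
\]
Weyl differencing gives $|W_h|^2\ll Q_1+\sum_{1\le l\le Q_1}\min\{Q_1,\|2hl\alpha\|^{-1}\}$. We sum over $h$ and use the divisor bound. Since $|\alpha-b/r|\le r^{-2}$, the standard estimate for the resulting sum \cite[Chapter~3]{Da} yields
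\begin{align*}
\sum_{1\le h\le H}|W_h|^2&\ll HQ_1+Q^\eps\sum_{1\le m\le2HQ_1}\min\{Q_1,\|m\alpha\|^{-1}\}\\
&\ll HQ_1+Q^\eps\Bigl(\frac{HQ_1}r+1\Bigr)(Q_1+r\log2r)\ll Q^{2\eps}HQ_1 .
\end{align*}
By the Cauchy--Schwarz inequality, $K\ll Q_1\delta_1+Q^\eps Q_1^{1/2}$. Dividing by $C$ proves the proposition.
\end{proof}

If $N\le Q^{5/2}$, we take $C=1$, or use $|S|\le3Q$ when $\delta>1/4$. If $N\ge Q^{5/2}$, then $\delta\le Q^{-1/2}$ and we take $C=\lfloor(Q\delta^2)^{-1/5}\rfloor\ge1$. This is allowed, because $C^2\delta\le Q^{-2/5}\delta^{1/5}\le Q^{-1/2}$. We obtain
\begin{equation}\label{eq:first}
|S|\ll\begin{cases}Q^{3+\eps}/N,&Q^2\le N\le Q^{5/2},\\[2pt] Q^{1+\eps}N^{-1/5},&Q^{5/2}\le N\le Q^4.\end{cases}
\end{equation}

\section{A covering theorem}

This section does not involve $\alpha$, $Q$ or $N$. We first show that a modulus can be reduced, by removing a factor from a small fixed set, so that every class of units modulo squares contains a small integer.

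\begin{lemma}\label{lem:residue}
Let $j\ge2$ be an integer, let $Y$ be sufficiently large in terms of $j$, and put $Z=Y^{1/j}$. There is a set $\mathcal D$ of $O_j(Z)$ positive integers with the following property. Every integer $1\le y\le Y$ can be written as $y=dy'$ with $d\in\mathcal D$, in such a way that for every $x$ coprime to $y'$ there is an integer $1\le s\le Z$ for which $sx$ is a square modulo $y'$.
\end{lemma}

\begin{proof}
Implied constants in this proof may depend on $j$. Put $\theta=1/(12j^2)$. Call a real primitive character $\chi$ of conductor $1<m\le Y$ \emph{bad} if
\[
\Bigl|\sum_{1\le n\le z}\chi(n)\Bigr|>Z^{1-\theta}\qquad\text{for some }z\le Z.
\]
In that case call $m$ a bad conductor. Such a sum is at most $m$ in absolute value, so every bad conductor exceeds $Z^{1-\theta}\ge Y^{1/(2j)}$.

We count the bad characters. Rounding $z$ down to a multiple of $Z^{1-\theta}/4$ leaves a sum of absolute value at least $Z^{1-\theta}/2$. There are $O(Z^\theta)$ rounded values of $z$. For each of them write
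\[
\Bigl(\sum_{1\le n\le z}\chi(n)\Bigr)^{2j}=\sum_{1\le n\le Y^2}c_n\chi(n).
\]
The $c_n$ do not depend on $\chi$ and are bounded by the divisor function $\tau_{2j}(n)$. The multiplicative large sieve \cite[Theorem~7.13]{IK} gives
\[
\sum_{m\le Y}\ \sum_{\substack{\chi\bmod m\\ \chi\text{ primitive}}}\Bigl|\sum_{1\le n\le z}\chi(n)\Bigr|^{4j}\ll Y^2\sum_{n\le Y^2}c_n^2\ll Y^{4+\theta}.
\]
Each bad character contributes $\gg Z^{4j(1-\theta)}=Y^{4-4\theta}$ for some rounded $z$. So there are $O(Z^\theta Y^{5\theta})=O(Y^{6\theta})$ bad characters.

Let $\mathcal D$ be the set of products of at most $2j$ bad conductors, with repetitions allowed and including the empty product. Then $|\mathcal D|\ll Y^{12j\theta}=Z$. Given $y\le Y$, divide it by bad conductors for as long as possible. This takes at most $2j$ steps. It gives $y=dy'$, where $d\in\mathcal D$ and no bad conductor divides $y'$.

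Let $\gcd(x,y')=1$, and let $\chi_0$ be the principal character modulo $y'$. Consider
\[
\Sigma=\sum_{1\le s\le Z}\ \sum_{\substack{\chi\bmod y'\\ \chi^2=\chi_0}}\chi(sx).
\]
The inner sum vanishes unless $sx$ is a square modulo $y'$, so it suffices to show that $\Sigma\ne0$. The principal character contributes $Z\varphi(y')/y'+O(\tau(y'))\gg Z/\log Y$. There are at most $2\tau(y')$ other characters in the sum. Each is induced by a primitive character $\chi^*$ that is not bad, so
\[
\Bigl|\sum_{1\le s\le Z}\chi(s)\Bigr|=\Bigl|\sum_{l\mid y'}\mu(l)\chi^*(l)\sum_{1\le n\le Z/l}\chi^*(n)\Bigr|\le\tau(y')Z^{1-\theta}.
\]
By the divisor bound, their total contribution is $O(Z^{1-\theta/2})$. Hence $\Sigma>0$ for large $Y$.
\end{proof}

\begin{proposition}\label{prop:cover}
Let $0<\eps<1/2$ and $1\le Y\le X\le Y^2$. There is a set $\mathcal W$ of non-zero vectors $(w_1,w_2)\in\Z^2$, with
\[
|\mathcal W|\ll_\eps X^{1/4+\eps}Y^{1/2},\qquad|w_1|\le2X^{1+\eps},\qquad|w_2|\le2X^\eps Y,
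\]
such that every primitive vector $(x,y)$ with $|x|\le X$ and $|y|\le Y$ lies in $T(w)$ for some $w\in\mathcal W$.
\end{proposition}

\begin{proof}
The vectors with $y=0$ lie in $T((1,0))$. Since $T(-w)=-T(w)$, it suffices to treat $y>0$ and then add the negatives of the vectors used. Note that
\begin{equation}\label{eq:line}
\det\bigl((x,y),(-y,0)\bigr)=y^2 .
\end{equation}
This proves the proposition if $Y$ is bounded in terms of $\eps$. Otherwise apply Lemma~\ref{lem:residue} with $j=\lceil3/\eps\rceil$, so that $Z^3\le X^\eps$, and write $y=dy'$ as in that lemma.

If $y'<X^{1/2}$, we use $w=(-y,0)$ and \eqref{eq:line}. The number of such $y$ is $\ll ZX^{1/2}\le ZX^{1/4}Y^{1/2}$.

Suppose that $y'\ge X^{1/2}$. Since $\gcd(x,y')=1$, there are integers $1\le s\le Z$ and $\rho$ with $\rho^2\equiv sx\pmod{y'}$. Put $U=y'^{1/2}X^{-1/4}\ge1$. Dirichlet's theorem, applied to $\rho/y'$, gives integers $u,t$ with
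\[
1\le u\le U,\qquad|t|\le y'/U,\qquad t\equiv\rho u\pmod{y'} .
\]
Then $x'=(sxu^2-t^2)/y'$ is an integer, and
\[
|x'|\le\frac{ZXU^2}{y'}+\frac{y'}{U^2}\le2ZX^{1/2}.
\]
We use the non-zero vector $w=(dx',\,d^2su^2)$. It satisfies
\[
\det\bigl((x,y),w\bigr)=d^2(sxu^2-y'x')=(dt)^2,
\]
so $(x,y)\in T(w)$. This vector depends only on $(d,s,u,x')$. The number of such quadruples is
\[
\ll Z\cdot Z\cdot Y^{1/2}X^{-1/4}\cdot ZX^{1/2}\le X^{1/4+\eps}Y^{1/2}.
\]
Finally, $d\le YX^{-1/2}$. Hence $|dx'|\le2ZY\le2X^{1+\eps}$, and
\[
d^2su^2\le Zd^2y'X^{-1/2}\le ZdYX^{-1/2}\le ZY^2/X\le X^\eps Y.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:squares}}

We return to the notation of Section~\ref{sec:sq}. We have $QN^{4/5}\le Q^{3/2}N^{5/8}$ exactly when $N\le Q^{20/7}$. In that range the theorem follows from \eqref{eq:first} and Lemma~\ref{lem:reduce}. Since $NA^{3/8}=Q^{3/2}N^{5/8}$, it remains to prove that
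\begin{equation}\label{eq:goal}
|S|\ll Q^\eps A^{3/8}\qquad\text{for }Q^{20/7}\le N\le Q^4.
\end{equation}
In this range $\delta\le Q^{-6/7}$ and $1\le A\le Q^{8/7}$. Therefore
\begin{equation}\label{eq:ranges}
\delta A^{5/8}\le Q^{-1/7}\le1,\qquad Q\delta=A/Q\le A^{3/8}.
\end{equation}
A non-zero integer vector $(0,b)$ has norm at least $1/\delta$. So for every non-zero $w=(r,b)\in\Z^2$,
\begin{equation}\label{eq:r}
\nu(w)<1/\delta\quad\Longrightarrow\quad1\le|r|\le Q^2/\delta\le Q^4 .
\end{equation}
Let $v_1,v_2$ and $\lambda_1,\lambda_2$ be as in Lemma~\ref{lem:norm}.

\smallskip
\emph{Case 1: $\lambda_1\le A^{-5/8}$.} By \eqref{eq:r} we may apply Lemma~\ref{lem:lines} with $w=v_1$. We have $A\nu(v_1)\le A^{3/8}$, so \eqref{eq:goal} follows from \eqref{eq:ranges}.

\smallskip
\emph{Case 2: $\lambda_1>A^{-5/8}$.} Put $X=2/\lambda_1$ and $Y=2/\lambda_2$. By Lemma~\ref{lem:norm}(ii),
\[
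2A^{3/8}<2A\lambda_1\le Y\le X<2A^{5/8},\qquad XY\le8A .
\]
In particular $1\le Y\le X\le Y^2$. By Lemma~\ref{lem:norm}(iii), every $v\in S$ has the form $xv_1+yv_2$, where $(x,y)$ is primitive, $|x|\le X$ and $|y|\le Y$. This change of basis preserves determinants.

Proposition~\ref{prop:cover} therefore covers $S$ by $O(X^{1/4+\eps}Y^{1/2})$ sets $T(w)$. Here $w=w_1v_1+w_2v_2$ is non-zero and, for $\eps<1/2$ and large $Q$,
\[
\nu(w)\le|w_1|\lambda_1+|w_2|\lambda_2\le8X^\eps<Q^{6/7}\le1/\delta .
\]
Divide each $w$ by the largest square that divides both its coordinates. This does not change $T(w)$, and it does not increase $\nu(w)$. The resulting vector satisfies the hypotheses of Lemma~\ref{lem:one}, with $|r|\le Q^4$, by \eqref{eq:r}. By \eqref{eq:ranges} it also satisfies
\[
\nu(w)\ge\lambda_1>A^{-5/8}\ge\delta .
\]
Lemma~\ref{lem:one} now shows that each of these sets $T(w)$ contains $O(Q^\eps)$ elements of $S$. Since $Y\le X$, we conclude that
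\[
|S|\ll Q^{2\eps}X^{1/4}Y^{1/2}\le Q^{2\eps}(XY)^{3/8}\ll Q^{2\eps}A^{3/8}.
\]
This proves \eqref{eq:goal}, and with it Theorem~\ref{thm:squares}. \qed

\end{document}
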